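\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\RP}{\mathbf{R}\mathrm{P}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tensor}{\otimes}
\newcommand{\smsh}{\wedge}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\tKO}{\widetilde{KO}}
\newcommand{\tK}{\widetilde{K}}

\begin{document}

\title[Positive scalar curvature and $\cA(1)$-modules]
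{Thom modules over $\cA(1)$ and positive scalar curvature for elementary abelian $2$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed manifolds of dimension at least five, with fundamental group an elementary abelian $2$-group, carry a metric of positive scalar curvature. The only obstructions are indices of Dirac operators. Thus the Gromov--Lawson--Rosenberg conjecture holds for these groups in every rank, as does its twisted form for manifolds which are not spin. We deduce the same criterion for spin manifolds whose fundamental group is a right-angled Coxeter group. The proof begins by computing the stable type, over $\cA(1)$, of the cohomology of every Thom spectrum over the classifying space. Projective spaces account for the reduced part of this module. Projective bundles account for the free part, by an estimate on the multiplicities of a polynomial at the points of $\F_2^r$.
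\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Write $H^*$ for mod $2$ cohomology and $V$ for an elementary abelian $2$-group of rank $r$. We abbreviate `positive scalar curvature' to `psc'.

Over $\cA(1)=\langle Sq^1,Sq^2\rangle$, the module $H^*BV$ is the sum of a small module, described by Yu \cite{Yu} and Bruner \cite{Bruner}, and a very large free module. Both contribute to $ko_*BV$. By work of Stolz, this is the group which decides whether a spin manifold with fundamental group $V$ has a psc metric. The Dirac operator sees some of the first contribution and none of the second. We show that everything it fails to see is represented by psc manifolds.

Here is the main result.

\begin{theorem}\label{main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq5$ whose fundamental group is an elementary abelian $2$-group.
\begin{enumerate}
\item If $M$ is spin, it has a psc metric iff the index $\alpha(M,s)\in KO_n$ of the Dirac operator is zero for every spin structure $s$ on $M$.
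\item If the universal cover of $M$ is spin, $M$ has a psc metric iff the twisted indices $\alpha_u(M)$ of Definition~\ref{indexdef} are all zero.
\item If the universal cover of $M$ is not spin, $M$ has a psc metric.
\end{enumerate}
\end{theorem}

The indices in (1) are the components of the Rosenberg index in $KO_n(\R V)$, so (1) is the Gromov--Lawson--Rosenberg conjecture for $V$. For example, every such spin manifold with $n\equiv3,5,6,7\pmod 8$ has a psc metric. In (2) and (3), $M$ need not be orientable.

Statement (1) remains true when $\pi_1M$ is a right-angled Coxeter group (Corollary~\ref{coxeter}). It also implies the conjecture for each finite group whose Sylow $2$-subgroups are elementary abelian and whose other Sylow subgroups are cyclic (Corollary~\ref{sylow}).

A manifold as in (2) has a bordism class in the spin bordism of a Thom spectrum $X$ over $BV$. We first show that $H^*X$ is stably a sum of suspended syzygies of five small modules (Proposition~\ref{stabletype}). It follows that the Adams spectral sequence for $ko_*X$ collapses (Theorem~\ref{collapse}). Apart from the free summand, each class in it is either detected by an index or is a multiple of a projective space.

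We then treat the free summand. Let $\theta$ be the top class of $\cA(1)$. The central result is that a class $g\in H^nX$, $n\geq5$, which vanishes on all psc manifolds satisfies $\theta g=0$ (Theorem~\ref{free}). To prove it we regard $\theta g$ as a polynomial on $V$. Projective bundles bound its degree in each of the $2^r-1$ directions (Section~\ref{sec:bundles}). On the other hand, the average of these degrees exceeds half the total degree. The two estimates are incompatible as soon as $n\geq5$.

We now place this among earlier results. The conjecture was proved for the trivial group by Stolz \cite{Stolz92}, for $\Z/2$, including the twisted cases, by Rosenberg and Stolz \cite{RS}, and for groups with periodic cohomology by Botvinnik, Gilkey and Stolz \cite{BGS}. It fails for some infinite groups (Schick \cite{Schick}). The groups $ko_*BV$ were computed by Yu \cite{Yu} and by Bruner and Greenlees \cite{BG}. Starting from the latter calculation, Malhotra \cite{Malhotra} treated spin manifolds in ranks two and three by constructing explicit projective bundles. We know of no earlier proof of (1) or (2) in general rank. For oriented manifolds, (3) is due to Botvinnik and Rosenberg \cite{BR} and Joachim \cite{Joachim}; the appendix gives a short proof of all of (3), using Joachim's observation that the $3$-torus is homologous to a sum of projective spaces.

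The plan of studying bundles with psc fibres through the induced maps of $\cA(1)$-modules is Stolz's. The modules $P_0$ and $R$, and the localization arguments made with them, are taken from \cite{Bruner}. For $r=1$, the relation between $Q_1$-local modules and twists of $KO$ is the subject of \cite{DKP}. Our argument is special to exponent two. In particular, it does not decide the toral classes left open in \cite{BR} and \cite{Hanke} for groups of odd order.

\section{Recollections}

We collect the geometric and algebraic results which we shall quote.

\begin{defn}
Let $\xi$ be a real representation of $V$ of dimension $k$, regarded also as a vector bundle over $BV$. A \emph{$\xi$-manifold} is a closed manifold $M$ with a map $f:M\lra BV$ and a spin structure on $TM\oplus f^*\xi$. Let $\Omega_n(V,\xi)$ be the bordism group of these, and let $\Omega_n^+(V,\xi)$ be the subgroup represented by psc manifolds.
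\end{defn}

We have $\Omega_n(V,\xi)=MSpin_n(X)$, where
\[
X=X(V,\xi)=\Sigma^{-k}(EV_+\smsh_V S^\xi).
\]
Its cohomology is $H^*BV\cdot U$, with $U$ in degree $0$ and $Sq^iU=w_i(\xi)U$. We often omit $U$, and treat the elements of $H^*X$ as polynomials on $V$.

The identities $(1+x)^2=1+x^2$ and
\[
(1+x)(1+y)(1+x+y)=1+(x^2+xy+y^2)+\cdots
\]
show that every pair $(w_1,w_2)$ is realized by a representation. If $\pi_1M=V$ and the universal cover of $M$ is spin, then $w_1(M)$ and $w_2(M)$ come from $BV$. Hence $M$ is a $\xi$-manifold for some $\xi$.

\begin{theorem}[\cite{GL}, \cite{RS}, \cite{EF}]\label{bordism}
Let $M$ be a connected $\xi$-manifold of dimension $n\geq5$ for which $f$ is an isomorphism on $\pi_1$. Then $M$ has a psc metric iff $[M]\in\Omega_n^+(V,\xi)$. The same holds with any group in place of $V$. If the universal cover of $M$ is not spin, the same holds with orientations in place of spin structures.
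\end{theorem}

\begin{theorem}[Stolz \cite{Stolz94}]\label{stolz}
For every space $Z$, the map $\kappa:MSpin_nZ\lra ko_nZ$ is onto after localization at $2$. Its kernel is then generated by total spaces of $\mathbf{H}\mathrm{P}^2$-bundles with isometric structure group over spin manifolds mapping to $Z$.
\end{theorem}

Apply this to the Thom space of $\xi$, and make the base of the bundle transverse to the zero section. We find that each element of the kernel of $\kappa:\Omega_n(V,\xi)\lra ko_nX$ has an odd multiple in $\Omega_n^+(V,\xi)$.

\medskip

All modules will be graded $\cA(1)$-modules, and all except $L=\F_2[x,x^{-1}]$ will be bounded below. An element of $N$ is \emph{hit} if it lies in $Sq^1N+Sq^2N$. Put
\[
\theta=Sq^2Sq^2Sq^2=Sq^5Sq^1 .
\]
Every module splits as $N=N^\red\oplus F$, with $F$ free and $\theta N^\red=0$. In a free module, the kernel of $\theta$ consists of the hit elements. By the theorem of Adams and Margolis, a map which is an isomorphism on $Q_0$ and $Q_1$ homology is a stable equivalence; in particular, a module with neither homology is free. Both homologies satisfy the K\"unneth formula. For all this see \cite{Margolis} or \cite[Section 2]{Bruner}.

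We need the following submodules of $L$:
\[
P_0=x^{-1}\F_2[x],\qquad P_1=x\F_2[x],\qquad G=x^2\F_2[x],\qquad D=\langle x^2,x^4\rangle .
\]
Let $\eta:\F_2\lra P_0$ be the inclusion of $x^0$, and let $R$ be its cokernel. Then $G/D\cong\Sigma^4R$, and $R$ is generated by its elements of degree $3$ mod $4$. We also need the three-dimensional module $C=\cA(1)/(Sq^1,Sq^2Sq^3)$.

\begin{prop}[{\cite[Section 4]{Bruner}}]\label{local}
The modules $P_0$ and $P_1$ have no $Q_0$ homology, and $R$ has no $Q_1$ homology. Hence, if $N$ has no $Q_0$ homology, $R\tensor N$ is free and $\eta\tensor1:N\lra P_0\tensor N$ is a stable equivalence.
\end{prop}

For $s\geq0$ let
\[
\cE^{s,n}(N)=\Ext_{\cA(1)}^{s,s+n}(N^\red,\F_2).
\]
This is the group of stable maps $\Omega^sN\lra\Sigma^{s+n}\F_2$, so it is functorial in $N$. We call $n$ the \emph{stem}. The whole of $\Ext(N,\F_2)$ is $\cE(N)\oplus\Hom(F,\F_2)$, and the second summand consists of the homomorphisms which vanish on $\Ker\,\theta$.

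Let $I=\Sigma^{-1}\Omega\F_2$ be the desuspended augmentation ideal, and let $h:I\lra\F_2$ be the nonzero map, which represents $h_0$. Then
\begin{equation}\label{shift}
\cE^{s,n}(I\tensor N)=\cE^{s+1,n}(N),
\end{equation}
and $h\tensor1$ induces multiplication by $h_0$. Thus tensoring with $I$ deletes the bottom row of the chart.

\begin{prop}\label{charts}
The five modules below are reduced, and their nonzero stems are among those listed. Each nonzero stem is an infinite $h_0$-tower, a finite $h_0$-tower beginning at $s=0$, or a single class which we call an $\eta$-class.
\begin{center}
\begin{tabular}{|l|ccc|}
\hline
 & infinite towers & finite towers & $\eta$-classes\\
\hline
$\F_2$ & $0 \bmod 4$ & & $1,2 \bmod 8$\\
$C$ & $0 \bmod 4$ & & $5,6 \bmod 8$\\
$G$ & $2 \bmod 4$ & $3 \bmod 4$ & \\
$P_0$ & & $3 \bmod 4$ & $1,2 \bmod 8$\\
$P_0\tensor D$ & & $1 \bmod 2$ & \\
\hline
\end{tabular}
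\end{center}
Of two $\eta$-classes in adjacent stems, the second is $h_1$ times the first. For $P_0$, the class in stem $8j+2$ has a nonzero $h_1$-multiple. In every case the periodicity class $\beta\in\Ext^{4,12}(\F_2,\F_2)$ acts injectively.
\end{prop}

These are the classical Adams charts for $ko$, $ksp$, $ko\smsh\RP_2^\infty$, $ko\smsh\RP_{-1}^\infty$ and $\Sigma^2ku\smsh\RP_{-1}^\infty$. Those for $G$ and $P_0$ are read off from their quotient maps to $\Sigma^4R$ and $R$, since the chart of $R$ has one infinite tower, beginning at $s=0$, in each stem $4j-1\geq-1$.

\section{The index}

\begin{defn}\label{indexdef}
A class $u\in\tKO_V^j(S^\xi)$ in equivariant $K$-theory determines a map $X\lra\Sigma^{j-k}KO$, and hence a $KO$-module map $KO\smsh X\lra\Sigma^{j-k}KO$. Let $\alpha_u$ denote the composite
\[
\Omega_n(V,\xi)\lra ko_nX\lra KO_nX\lra KO_{n+k-j},
\]
and also its restrictions to the second and third groups.
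\end{defn}

If $\xi=0$, then $\tKO_V^*(S^0)=RO(V)\tensor KO^*$. For a character $\chi$, the invariant $\alpha_\chi(M)$ is the index of the Dirac operator for the spin structure of $M$ altered by $\chi$. So part (1) of Theorem~\ref{main} is a case of part (2). In general $\tKO_V^*(S^\xi)$ is described by graded modules over the crossed product of $V$ with the Clifford algebra of $\xi$ (Karoubi \cite{Karoubi}). The $\alpha_u$ are then the indices with flat coefficients which occur in the twisted form of the conjecture \cite{RS}. We shall only use the definition above.

\begin{prop}\label{vanishing}
Every $\alpha_u$ vanishes on $\Omega_n^+(V,\xi)$.
\end{prop}

\begin{proof}
Using periodicity and adding trivial summands to $\xi$, we may assume $j=0$. Let $\widetilde M\lra M$ be the principal $V$-bundle classified by $f$. The flat sphere bundle $Y=\widetilde M\times_VS^\xi$ is spin, and its map to the Thom space of $\xi$ represents $[M]$. By the index theorem, $\alpha_u(M)$ is the index of the Dirac operator of $Y$ with coefficients in the virtual bundle induced by $u$ \cite{LM}.

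Write $u$ as a difference of $V$-bundles over $S^\xi$ with invariant connections. Give $Y$ the metric which is locally the product of a psc metric on $M$ and a round metric of large radius. Its scalar curvature is at least that of $M$, while the curvature of the coefficient bundles tends to zero as the radius grows. By the Lichnerowicz formula the operators are eventually invertible.
\end{proof}

\begin{lemma}\label{rational}
If $w_1(\xi)\neq0$ then $X[1/2]\simeq0$. If $w_1(\xi)=0$, the bottom cell $S^0\lra X$ is an equivalence away from $2$, and some $\alpha_u$ is injective on $ko_*X\tensor\Q$.
\end{lemma}

\begin{proof}
The homology of $X$ with coefficients in $\Z[1/2]$ is that of $V$, twisted by $w_1(\xi)$. This gives the first two statements. For the last, let $u$ be the transfer, from the trivial subgroup, of the generator of $\tKO^k(S^\xi)$. As $V$ preserves the orientation of $\xi$, this class has degree $2^r$ on the bottom cell.
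\end{proof}

\section{The stable type of the Thom modules}

Write $\xi$ as a sum of characters. Let $q(v)\in\Z/4$ be the number of them which are nontrivial on $v$, and let $b(v,v')\in\F_2$ be the number which are nontrivial on both $v$ and $v'$. Then $b$ is symmetric and bilinear, and
\[
q(v+v')=q(v)+q(v')+2b(v,v'),\qquad b(v,v)\equiv q(v)\pmod 2 .
\]
The values of $w_1(\xi)$ and $w_2(\xi)$ at $v$ are $q(v)$ and $\binom{q(v)}2$ mod $2$, so $q$ determines these classes. If $\xi$ and $\xi'$ have the same $q$, then $\xi\oplus3\xi'$ and $4\xi'$ are spin representations. Thom isomorphisms then identify their bordism groups, their $\cA(1)$-modules and their indices. We may therefore replace $\xi$ by any representation with the same form.

Let $\form a$ be the form of $a$ copies of the sign representation $\sigma$ of $\Z/2$. Let $\rho$ be the sum of the three nontrivial characters of $(\Z/2)^2$. Let $\mathsf H_-$ be the form of $\rho$, and let $\mathsf H_+$ be that of $\rho\oplus2\sigma_1\oplus2\sigma_2$, where $\sigma_1,\sigma_2$ are the coordinate characters.

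Call $q$ \emph{nonsingular} if $q(v)\neq0$ for all nonzero $v$ in the radical of $b$. Since $q$ is linear on the radical, every form is the orthogonal sum of a nonsingular form and copies of $\form0$. A nondegenerate symmetric bilinear form over $\F_2$ has a symplectic or an orthonormal basis, and
\[
\mathsf H_-\oplus\mathsf H_-\cong\mathsf H_+\oplus\mathsf H_+,\qquad
\form2\oplus\mathsf H_-\cong\form2\oplus\mathsf H_+ .
\]
So a nonsingular form has one of four types:
\begin{enumerate}
\item[(a)] a sum of copies of $\mathsf H_+$ and at most one $\mathsf H_-$;
\item[(b)] the sum of $\form2$ and copies of $\mathsf H_+$;
\item[(c)] a nonempty sum of copies of $\form1$ and $\form3$;
\item[(d)] the sum of $\form2$ and a form of type (c).
\end{enumerate}

Orthogonal sums give smash products of Thom spectra. The cohomology modules belonging to $\form1$, $\form2$ and $\form3$ are $\Sigma^{-1}P_1$, $\Sigma^{-2}G$ and $\Sigma P_0$. Let $H_\pm$ be the modules belonging to $\mathsf H_\pm$.

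\begin{lemma}\label{planes}
There is a stable equivalence $I\lra H_+$ whose composite with the augmentation $H_+\lra\F_2$ is $h$. The submodule of $H_-$ generated by $U$ is $C$, and it has a free complement.
\end{lemma}

\begin{proof}
Put $e=xy(x+y)$ and $c=x^2+xy+y^2$. We have $H_\pm=\F_2[x,y]U$ and $Sq^1U=0$. The class $Sq^2U$ is $xyU$ in $H_+$ and $cU$ in $H_-$. In both modules the $Q_0$ homology is spanned by $U$, and $Q_1U=eU$.

Since $Q_1e=e^2$, the map $fU\mapsto ef$ identifies the $Q_1$ homology of $H_\pm$ with that of the ideal $(e)$. The $Q_1$ homology of $\F_2[x,y]$ has basis $1,x^2,y^2,x^2y^2$. In degrees at least $2$, the quotient $\F_2[x,y]/(e)$ is the sum of the polynomial rings of the three lines. Its $Q_1$ homology therefore has basis $1,x^2,y^2,x^2y^2,xy$. Finally, $Q_1(xy)=ec$. Hence the $Q_1$ homology of $H_\pm$ is spanned by $cU$.

In $H_-$ we have $Sq^3U=eU$ and $Sq^2(eU)=0$. So $U$ generates a copy of $C$, which carries both homologies. The quotient is free.

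The module $I$ is generated by the classes $i_0=Sq^1$ and $i_1=Sq^2$, subject to $Sq^1i_0=0$ and $Sq^2i_1=Sq^3i_0$. Its $Q_0$ and $Q_1$ homologies are spanned by $i_0$ and $Sq^1i_1+Sq^2i_0$. Sending $i_0$ to $U$ and $i_1$ to $(x+y)U$ respects the relations, and takes these two classes to $U$ and $cU$.
\end{proof}

\begin{lemma}\label{inclusion}
The inclusion $\iota:P_1\lra P_0$ is stably isomorphic to $h\tensor1:I\tensor P_0\lra P_0$.
\end{lemma}

\begin{proof}
The composite of $\eta$ with $P_0\lra P_0/P_1$ is the inclusion of the top class of a suspension of $\cA(0)$. Its fibre in the stable category is $h$. Completing to a map of triangles gives $j:I\lra P_1$ with $\iota j=\eta h$. As $\eta$ is an isomorphism on $Q_1$ homology, so is $j$. Both therefore become stable equivalences on tensoring with $P_0$. By Proposition~\ref{local}, $\iota\tensor P_0$ is stably isomorphic to $\iota$.
\end{proof}

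For $v\in V$ let $\ev_v:H^nX\lra\F_2$ be evaluation of polynomials at $v$. If
\begin{equation}\label{congruence}
n+1+q(v)\equiv0\pmod4,
\end{equation}
then $\RP^n\lra B\langle v\rangle\lra BV$ is a $\xi$-manifold, and its homology class is $\ev_v$. Call $v$ \emph{characteristic} if $b(v,v')=b(v',v')$ for all $v'$. This means that the component of $v$ is nonzero in each summand $\form1$ or $\form3$ and is zero in each summand $\mathsf H_\pm$.

\begin{prop}\label{stabletype}
Let $q$ be nonsingular. Then $H^*X$ is stably equivalent to a suspension of $I^{\tensor\ell}\tensor N_0$ for some $\ell\geq0$, where $N_0$ is
\[
\text{\textup{(a)} $\F_2$ or $C$},\qquad \text{\textup{(b)} $G$},\qquad
\text{\textup{(c)} $P_0$},\qquad \text{\textup{(d)} $P_0\tensor D$}
\]
according to the type of $q$. Suppose that the stem $\cE^{*,n}(H^*X)$ is nonzero and comes from a finite tower of $N_0$. Then its bottom class is represented by $\ev_v$, for a characteristic vector $v$ satisfying \eqref{congruence}.
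\end{prop}

\begin{proof}
Write $H^*X$ as a tensor product. Replace each factor $P_1$ by $P_0$ and each factor $H_+$ by $\F_2$, and call the result $N$. Let $\ell$ be the number of factors replaced. By the two lemmas, the evident map $H^*X\lra N$ is stably $h^{\tensor\ell}\tensor1$. By \eqref{shift}, it induces multiplication by $h_0^\ell$ from $\cE^{0,n}(N)$ to $\cE^{0,n}(H^*X)=\cE^{\ell,n}(N)$.

A suspension of $N_0$ is a submodule of $N$, and the inclusion is a stable equivalence. In type (a) this is Lemma~\ref{planes}, and in type (b) it is an equality. In type (c) we take $x^0\tensor\cdots\tensor x^0\tensor P_0$ and use Proposition~\ref{local}. In type (d) we also use $G/D\cong\Sigma^4R$. This proves the first statement.

Let $v$ be characteristic and satisfy \eqref{congruence}. Then $\ev_v$ factors through $N$. Indeed, apply the augmentation to the factors in which $v$ is zero, multiply the other factors together in $L$, and take the coefficient in a degree congruent to $3$ mod $4$. Each step is $\cA(1)$-linear. It remains to choose $v$ so that this homomorphism is nonzero on the copy of $N_0$.

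In type (b) the finite towers have $n\equiv1\pmod4$, and we take the nonzero vector of $\form2$. In types (c) and (d), suppose there are $a_1$ summands $\form1$ and $a_3$ summands $\form3$. In type (c) the finite towers have $n\equiv a_3-a_1+3\pmod4$, and the unique characteristic vector has $q(v)=a_1-a_3$. In both types \eqref{congruence} holds, and $\ev_v$ is nonzero on the unique class of degree $n$ in the copy of $N_0$. In type (d) the finite towers have $n\equiv a_3-a_1+1\pmod2$. The two characteristic vectors have $q(v)=a_1-a_3$ and $a_1-a_3+2$, so one of them satisfies \eqref{congruence}. Its evaluation is $1$ on the generator $x^i\tensor x^2$ of $P_0\tensor D$ in this degree.
\end{proof}

\section{The $ko$-homology of the Thom spectra}

Write an arbitrary form as $\form0^{\oplus a}\oplus q'$ with $q'$ nonsingular. We have $\RP^\infty_+\simeq S^0\vee\RP^\infty$ stably, and $\RP^\infty$ is the Thom space of $\sigma$. Hence
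\begin{equation}\label{splitting}
X\simeq\bigvee_{S\subset\{1,\ldots,a\}}Z_S,\qquad Z_S=\Sigma^{|S|}X_S,
\end{equation}
where $X_S$ is the Thom spectrum of the nonsingular form $\form1^{\oplus S}\oplus q'$.

We record two properties of this splitting. First, the projection $p_S:X\lra Z_S$ is induced by a quotient map of $V$ and the equivariant inclusions $S^0\lra S^\sigma$. So every index on $Z_S$ pulls back to an index on $X$. Second, the idempotent with image $Z_S$ is an integral linear combination of maps induced by endomorphisms of $V$ which preserve $\xi$, namely those which kill some of the summands $\form0$. So it preserves $\Omega_n^+(V,\xi)$.

\begin{theorem}\label{collapse}
The Adams spectral sequence $\Ext_{\cA(1)}(H^*X,\F_2)\Longrightarrow (ko_*X)^\wedge_2$ collapses, for every $V$ and $\xi$.
\end{theorem}

\begin{proof}
By \eqref{splitting} we may assume that $q$ is nonsingular. Then $\cE(H^*X)$ is one of the charts of Proposition~\ref{charts}, shifted and with some bottom rows deleted. Suppose inductively that the differentials before $d_i$ are zero. The summand $\Hom(F,\F_2)$ is killed by $\beta$, which acts injectively in positive filtration. So $d_i$ vanishes on this summand.

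There remain three kinds of adjacent nonzero stems. An $h_0$-torsion class cannot hit an infinite tower. An $\eta$-class cannot hit the preceding $\eta$-class, which has lower filtration. For $P_0$, stem $8j+3$ is killed by $h_1$, so it cannot hit the class in stem $8j+2$.
\end{proof}

The homology class of a $\xi$-manifold is an $\cA(1)$-homomorphism $H^*X\lra\Sigma^n\F_2$. By Theorems~\ref{stolz} and~\ref{collapse}, every such homomorphism occurs.

\begin{corollary}\label{hit}
A class in $H^nX$ vanishes on all $n$-dimensional $\xi$-manifolds iff it is hit. \qed
\end{corollary}

Next we show that the index detects the $\eta$-classes. These occur only in types (a) and (c).

\begin{lemma}\label{unit}
If $q$ has type \textup{(a)} or \textup{(c)}, there is a class $u$ for which the map $KO\smsh X\lra\Sigma^{j-k}KO$ is an equivalence mod $2$.
\end{lemma}

\begin{proof}
The property is preserved by smash products, so we need only treat $\form1$, $\form3$ and $\mathsf H_\pm$. It is enough to find $u$ whose complexification freely generates $\tK_V^*(S^\xi)$ over $K^*$. For the augmentation ideal of $R(V)$ is nilpotent mod $2$, so by the completion theorem \cite{AS} this class then generates $K^*(X;\Z/2)$. The corresponding map of $K$-modules is thus a mod $2$ equivalence. So is the map of $KO$-modules, because $K$ is the cofibre of the nilpotent Hopf map on $KO$.

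For $\xi=\sigma$, the cofibre sequence $V_+\lra S^0\lra S^\sigma$ identifies $\tK_V^*(S^\sigma)$ with $K^*\cdot(1-\sigma)$, and the generator lifts to real $K$-theory.

For $\xi=3\sigma$, smash this sequence with $S^{3\sigma}$. The connecting map is the transfer, so $\tK_V^*(S^{3\sigma})$ is the quotient of $\tK_V^*(S^{4\sigma})$ by the multiples of $1+\sigma$. Let $u$ be the restriction of the real Thom class of the spin representation $4\sigma$.

For $\mathsf H_\pm$, let $\widetilde V$ be the pullback of $Spin(\xi)\lra SO(\xi)$ to $V$. It is dihedral or quaternion of order $8$. The Thom isomorphism for $\widetilde V$ identifies $\tK_V^*(S^\xi)$ with the free $K^*$-module on those irreducible representations of $\widetilde V$ which are nontrivial on the centre. There is just one, and it is real or quaternionic. Let $u$ be its product with the real Thom class.
\end{proof}

\begin{prop}\label{detect}
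Let $q$ be nonsingular. If $z\in(ko_nX)^\wedge_2$ is detected in $\cE(H^*X)$ by an $\eta$-class or by an element of an infinite tower, then $\alpha_u(z)\neq0$ for some $u$.
\end{prop}

\begin{proof}
In the second case $z$ has infinite order, and Lemma~\ref{rational} applies. In the first case, the $2$-primary groups $ko_{n+8i}X$ are finite. Since $\beta$ detects the Bott class, Proposition~\ref{charts} and Theorem~\ref{collapse} show that $z$ has nonzero image in $(KO_nX)_{(2)}$. In these stems the elements of positive Adams filtration form a group of order at most $2$, and they include all multiples of the Bott class. So $(KO_nX)_{(2)}$ has order $2$. For $u$ as in Lemma~\ref{unit}, the kernel of $\alpha_u$ on this group is $2$-divisible, and hence zero.
\end{proof}

\section{Projective bundles}\label{sec:bundles}

In this section $g\in H^nX$ is a class which vanishes on every $n$-dimensional psc $\xi$-manifold, with $n\geq5$. Put
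\[
f=\theta g,\qquad d=\deg f=n+6,
\]
and suppose that $f\neq0$. Adding a hit element to $g$ changes neither the hypothesis nor $f$.

Fix $v\neq0$ and a decomposition $V=\langle v\rangle\times V'$. Let $\lambda$ be the nontrivial character which is trivial on $V'$, and let $t=w_1(\lambda)$. Write $f=\sum f_it^i$ with $f_i\in H^*BV'$, and let $\delta(v)$ be the degree of $f$ in $t$. It is the degree of the polynomial $s\mapsto f(y+sv)$, so it does not depend on $V'$. Our aim is to bound it. From now on we take $q(v)\in\{0,1,2,3\}$.

Write $\xi=\xi_0\oplus(\xi_1\tensor\lambda)$, where $\xi_0$ and $\xi_1$ are representations of $V'$. Then $\dim\xi_1\equiv q(v)\pmod4$, and $w=w_1(\xi_1)$ is the restriction of $b(v,-)$ to $V'$.

Let $W$ be an elementary abelian $2$-group mapping onto $V'$. Let $E$ be an $m$-dimensional representation of $W$ with
\[
m\geq3,\qquad m+q(v)\equiv0\pmod4,\qquad w_1(E)=w .
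\]
Put $\zeta=\xi_0\oplus\xi_1\oplus E$, and write $1/w(E)=\sum\bar w_j$ for the inverse of the total Stiefel--Whitney class. Define
\[
\tau:H^*X(V,\xi)\lra H^{*-m+1}X(W,\zeta),\qquad
\tau\Big(\sum a_it^i\Big)=\sum a_i\,\bar w_{i-m+1} .
\]

\begin{lemma}\label{transfer}
The map $\tau$ is $\cA(1)$-linear, and $\tau(g)$ is hit. In particular $\tau(f)=0$.
\end{lemma}

\begin{proof}
Map the projective bundle $\pi:P(E)\lra BW$ to $BV$, using the tautological line bundle as $\lambda$. Then $\tau$ is the integration along the fibre $\pi_!$. The vertical tangent bundle $T$ satisfies $T\oplus\R=E\tensor\lambda$. The bundle $E\oplus\xi_1$ is oriented and has rank divisible by $4$, so tensoring it with $\lambda$ does not change $w_1$ or $w_2$. Thus $T\oplus\xi$ and $\pi^*\zeta$ have the same $w_1$ and $w_2$. Linearity now follows from the formula $Sq\,\pi_!(a)=\pi_!(Sq(a)\,w(T)^{-1})$.

For the same reason, if $Y$ is a $\zeta$-manifold then the total space of $P(E)$ over $Y$ admits the structure of a $\xi$-manifold. It is a flat bundle with fibre $\RP^{m-1}$, $m-1\geq2$, so shrinking the fibres gives it a psc metric. The value of $g$ on it is the value of $\tau(g)$ on $Y$. Hence $\tau(g)$ vanishes on all $\zeta$-manifolds, and Corollary~\ref{hit} applies.
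\end{proof}

The \emph{generic} choice of $E$ has $W=V'\times(\Z/2)^{m-1}$. Its summands have first Stiefel--Whitney classes $y_1,\ldots,y_{m-1}$ and $w+\sum y_i$.

\begin{lemma}\label{crude}
We have $\delta(v)\leq8-q(v)$. If $w=0$, then $f_{7-q(v)}=0$.
\end{lemma}

\begin{proof}
Take the generic $E$ with $m=8-q(v)\geq5$. We claim that for $j\geq2$ the polynomial $\bar w_j$ has degree exactly $j$ in the $y_i$. Its part of that degree is obtained by putting $w=0$. Specialize the $m$ classes, whose sum is now zero, to $x,y,x+y,z,z,0,\ldots,0$. For $j$ even the coefficient of $z^j$ in $\bar w_j$ is $1$. For $j\geq3$ odd the coefficient of $z^{j-3}$ is $xy(x+y)$. This proves the claim.

If $\delta(v)>m$, the leading term of $f$ therefore contributes a term to $\tau(f)$ which nothing can cancel. So $\delta(v)\leq m$, and then $0=\tau(f)=f_{m-1}+wf_m$.
\end{proof}

When $q(v)$ is $0$ or $1$ there are also bundles with fibres $\RP^3$ or $\RP^2$, and these usually give a much better bound.

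\begin{lemma}\label{sharp}
Suppose that $q(v)=\epsilon\in\{0,1\}$ and $\delta(v)>4-\epsilon$. Then $d\geq14-\epsilon$. If $q$ is identically zero, then $d\geq18$.
\end{lemma}

\begin{proof}
If $\epsilon=1$, choose $V'=v^\perp$, so that $w=0$. Suppose that $\epsilon=0$ and $w\neq0$. Take the generic $E$ with $m=4$. Its classes $w_2,w_3,w_4$ are algebraically independent over $H^*BV'$. Since $\delta(v)\leq8$,
\begin{align*}
\tau(f)={}&f_3+f_4w+f_5(w^2+w_2)+f_6(w^3+w_3)\\
&+f_7(w^4+w^2w_2+w_2^2+w_4)+f_8(w^5+w^2w_3+ww_2^2).
\end{align*}
The coefficients of $w_4$, $w_2^2$, $w_3$ and $w_2$ show in turn that $f_7$, $f_8$, $f_6$ and $f_5$ vanish. This contradicts $\delta(v)>4$.

We may therefore assume $w=0$, so that $q=\form\epsilon\oplus q'$. Let $N$ be the Thom module of $q'$. Writing the Thom class of $\form\epsilon$ as $t^\epsilon$, we identify $H^*X$, up to suspension, with $t^\epsilon\F_2[t]\tensor N$. For the rest of the proof, exponents of $t$ refer to this description. By Lemma~\ref{crude}, the only exponent greater than $6$ which can occur in $f$ is $8$.

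Take $W=V'\times(\Z/2)^2$ and $E=\rho\oplus\R^{1-\epsilon}$. Then $\tau=\tau_0\tensor1$, where
\[
\tau_0:t^\epsilon\F_2[t]\lra\Sigma^3H_-,\qquad \tau_0(t^i)=\bar w_{i-3}(\rho)\,U .
\]
Follow $\tau_0$ by a retraction onto $\Sigma^3C$, which exists by Lemma~\ref{planes}. The composite takes $t^3,t^5,t^6$ to a basis, and kills the other powers of $t$. Its kernel is the direct sum of the submodules
\[
K_1=\langle t^i\mid i\in\{0,1,2,4\},\ i\geq\epsilon\rangle,\qquad K_2=t^7\F_2[t].
\]
The image of $g$ in $\Sigma^3C\tensor N$ is hit, by Lemma~\ref{transfer}. So after adding a hit element we may write $g=g_1+g_2$ with $g_i\in K_i\tensor N$. Let $\bar g$ be the image of $g_2$ in
\[
(K_2/\langle t^8\rangle)\tensor N=\Sigma^8R\tensor N .
\]
Since $\theta g_2\in t^8\tensor N$, we have $\theta\bar g=0$.

We claim that $\bar g$ is hit. If $w_1\neq0$ on $V'$, then $N$ has no $Q_0$ homology. So $R\tensor N$ is free, and the claim follows. Otherwise the $Q_0$ homology of $N$ is spanned by its bottom class, and the kernel of the augmentation $\Sigma^8R\tensor N\lra\Sigma^8R$ is free. The image of $\bar g$ in $\Sigma^8R$ is a multiple of $t^{n+\epsilon}$. If $n+\epsilon\not\equiv3\pmod4$, this image is hit. If $n+\epsilon\equiv3\pmod4$, the coefficient is the value $\ev_v(g)$ of $g$ on the psc manifold $\RP^n$, so it is zero. In either case $\bar g$ differs by a hit element from an element of the free kernel. That element is killed by $\theta$, and so it is hit. This proves the claim.

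It follows that $g_2$ differs by a hit element from $t^8\tensor g'$, for some $g'\in N$. As $t^8$ is annihilated by $Sq^1$ and $Sq^2$,
\[
f=\theta g_1+t^8\tensor\theta g'.
\]
The first term has exponents at most $4$, so the hypothesis on $\delta(v)$ forces $\theta g'\neq0$. Hence $d=14-\epsilon+\deg g'\geq14-\epsilon$. If $q=0$, then $N=H^*BV'$ is unstable. Since $\theta$ has excess $4$, we then have $\deg g'\geq4$.
\end{proof}

\section{The free summand}

The upper bounds just obtained are opposed by the following lower bound.

\begin{lemma}\label{average}
If $f$ is a nonzero homogeneous polynomial of degree $d$ on $V=\F_2^r$, then
\[
\sum_{v\neq0}\delta(v)\geq2^{r-1}d .
\]
\end{lemma}

\begin{proof}
The coefficient of $s^i$ in $f(y+sv)$ is the term of degree $d-i$ in the Taylor expansion of $f$ at $v$. So the multiplicity of $f$ at $v$ is $d-\delta(v)$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the multiplicities of a nonzero polynomial of degree $d$ at the points of $\F_2^r$ sum to at most $2^{r-1}d$. The origin contributes $d$. Hence
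\[
\sum_{v\neq0}(d-\delta(v))\leq(2^{r-1}-1)d. \qedhere
\]
\end{proof}

\begin{theorem}\label{free}
Let $n\geq5$. If $g\in H^nX$ vanishes on all psc $\xi$-manifolds, then $\theta g=0$. Equivalently, every homomorphism $H^*X\lra\Sigma^n\F_2$ which vanishes on $\Ker\,\theta$ is the homology class of a psc $\xi$-manifold.
\end{theorem}

\begin{proof}
The two statements are dual. We prove the first by induction on $r$, the case $r=0$ being trivial. Suppose that $f=\theta g$ is nonzero. It has degree $d\geq11$. Put $\Delta=\sum_{v\neq0}\delta(v)$, so that $\Delta\geq2^{r-1}d$. Lemma~\ref{crude} gives $\Delta\leq8(2^r-1)$, whence $d\leq15$.

If $q=0$, Lemma~\ref{sharp} now gives $\delta(v)\leq4$ for all $v$, which is impossible. So assume $q\neq0$. Since $q$ mod $2$ is linear, either all values of $q$ are even, or exactly half are odd.

\smallskip
\emph{The cases $d=11,12$.} By Lemmas~\ref{crude} and~\ref{sharp}, $\delta(v)$ is at most $4$, $3$, $6$ or $5$ according as $q(v)$ is $0$, $1$, $2$ or $3$. If $q$ takes odd values, then
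\[
\Delta\leq5\cdot2^{r-1}+6(2^{r-1}-1)<11\cdot2^{r-1}.
\]
Otherwise $q/2$ is a quadratic form over $\F_2$, and so it vanishes on at least a quarter of $V$. Then
\[
\Delta\leq4(2^r-1)+2\cdot\tfrac34\cdot2^r<11\cdot2^{r-1}.
\]

\smallskip
\emph{The case $d=13$.} Here $\delta(v)\leq7$ when $q(v)$ is odd, and $\delta(v)\leq6$ when $q(v)$ is even. So
\[
\Delta\leq7\cdot2^{r-1}+6(2^{r-1}-1)<13\cdot2^{r-1}.
\]

\smallskip
\emph{The cases $d=14,15$.} The restriction of $g$ to a proper subgroup of $V$ vanishes on all psc manifolds over that subgroup. By induction, $f$ restricts to zero there. So $f$ is divisible by every nonzero linear form, and $\delta(v)\geq2^{r-1}$ for all $v$. Some $v$ has $q(v)\neq0$, and hence $\delta(v)\leq7$. Therefore $r\leq3$, and
\[
\Delta\leq8(2^r-1)-1<14\cdot2^{r-1}.
\]

\smallskip
Each case contradicts Lemma~\ref{average}.
\end{proof}

\section{The proof of the main theorem}

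In view of Theorem~\ref{bordism}, parts (1) and (2) of Theorem~\ref{main} are consequences of the following statement about bordism classes. Part (3) is proved in the appendix.

\begin{theorem}\label{kernel}
For every $V$ and $\xi$, and every $n\geq5$,
\[
\Omega_n^+(V,\xi)=\bigcap_u\Ker\,\alpha_u .
\]
\end{theorem}

\begin{proof}
One inclusion is Proposition~\ref{vanishing}. For the other, suppose that all indices of $[M]$ vanish. We show that both a power of $2$ times $[M]$ and an odd multiple of $[M]$ lie in $\Omega_n^+(V,\xi)$.

By Lemma~\ref{rational}, a power of $2$ times $[M]$ is either zero, or is represented by a spin manifold $M'$ with constant map to $BV$. In the second case the same lemma gives $\widehat A(M')=0$. Then $\alpha(2M')=0$, so $2M'$ is spin bordant to a psc manifold \cite{Stolz92}.

Now work at $2$. Let $A\subset(ko_nX)^\wedge_2$ be the completion of $\kappa(\Omega_n^+(V,\xi))$. The bordism groups are finitely generated, so by Theorem~\ref{stolz} it is enough to show that $\kappa[M]\in A$. The idempotents of the splitting \eqref{splitting} preserve $A$. So it is enough to show, for each $S$, that $z=p_S\kappa[M]$ lies in $p_SA$. All indices on $Z_S$ vanish on $z$ and on $p_SA$.

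Write $\Ext(H^*Z_S,\F_2)=\cE\oplus\Hom(F,\F_2)$. By Theorem~\ref{free}, every element of $\Hom(F,\F_2)$ in degree $n$ is the homology class of an element of $p_SA$. After subtracting such an element, we may suppose that $z$ is zero or is detected by a nonzero class in $\cE$. Proposition~\ref{detect} shows that such a class lies in a finite tower.

By Proposition~\ref{stabletype}, the bottom of this tower is represented by $\ev_v$, where $v$ is a characteristic vector for $\form1^{\oplus S}\oplus q'$ which satisfies \eqref{congruence} in degree $n-|S|$. The coordinates of $v$ indexed by $S$ are all $1$. Regard $v$ as an element of $V$ by setting the remaining coordinates equal to $0$. The value of the form on it drops by $|S|$, so \eqref{congruence} holds for $(V,\xi)$ in degree $n$. Hence $\RP^n\lra B\langle v\rangle$ is a psc $\xi$-manifold. On $H^*Z_S$, which consists of the polynomials in the relevant coordinates divisible by those in $S$, its homology class is $\ev_v$.

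Correct $p_S\kappa[\RP^n]$ by an element of $p_SA$ as above, so as to remove its component in $\Hom(F,\F_2)$. We obtain $y\in p_SA$ which is detected by the bottom of the tower. The classes $2^iy$ are detected by the successive elements of the tower. Subtracting them from $z$ raises its Adams filtration until it vanishes. So $z$ is a multiple of $y$.
\end{proof}

\section{Other fundamental groups}

A \emph{right-angled Coxeter group} is generated by finitely many involutions, the only further relations being that certain pairs of them commute.

\begin{corollary}\label{coxeter}
Let $M$ be a closed connected spin manifold of dimension $n\geq5$ whose fundamental group $\Gamma$ is a right-angled Coxeter group. Then $M$ has a psc metric iff $\alpha(M,s)=0$ for every spin structure $s$.
\end{corollary}

\begin{proof}
Necessity is the theorem of Lichnerowicz and Hitchin. For the converse, let $S$ run over the sets of pairwise commuting generators. Each $S$ generates an elementary abelian subgroup $V_S$. Write $i_S$ for its inclusion, and $r_S:\Gamma\lra V_S$ for the retraction which kills the other generators.

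The space $B\Gamma$ is the union of the subproducts $(\RP^\infty)^S$ of a product of projective spaces. The stable splitting of the product restricts to a splitting $B\Gamma_+\simeq\bigvee_S(\RP^\infty)^{\smsh S}$ \cite{BBCG}. The idempotent belonging to $S$ is $\sum_{T\subset S}(-1)^{|S|-|T|}i_Tr_T$. So $[M]\in MSpin_nB\Gamma$ is an integral linear combination of the classes $i_{S*}r_{S*}[M]$.

The indices of $r_{S*}[M]$ are among the $\alpha(M,s)$. By Theorem~\ref{kernel}, each $r_{S*}[M]$ is therefore represented by a psc manifold. Hence so is $[M]$, and Theorem~\ref{bordism} applies.
\end{proof}

\begin{corollary}\label{sylow}
Let $\Gamma$ be a finite group whose Sylow $2$-subgroups are elementary abelian and whose other Sylow subgroups are cyclic. A closed connected spin manifold of dimension $n\geq5$ with fundamental group $\Gamma$ has a psc metric iff its Rosenberg index in $KO_n(\R\Gamma)$ is zero.
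\end{corollary}

\begin{proof}
Necessity is standard. Kwasik and Schultz \cite{KS} showed that such a manifold has a psc metric if its covers belonging to the Sylow subgroups do. The Rosenberg indices of these covers are restrictions of the given one, so they vanish. Now apply Theorem~\ref{main} at $2$, and the conjecture for cyclic groups \cite{BGS} at the odd primes.
\end{proof}

This includes the groups $SL_2(\F_{2^k})$, the groups $PSL_2(\F_p)$ for primes $p\equiv\pm3\pmod8$, and the Janko group $J_1$.

\section{A final example}

Lemma~\ref{transfer} says that $\tau(g)$ is hit. One might hope to use only the weaker statement $\tau(\theta g)=0$, but this is not enough in low dimensions. Let $r=2$, $\xi=0$ and $g=x^3y^3$. Then
\[
\theta g=x^8y^4+x^4y^8 ,
\]
and in each of the three directions the only positive powers of $t$ in this polynomial are $t^4$ and $t^8$. For an oriented bundle of rank $4$ we have $\bar w_1=\bar w_5=0$, and for one of rank $8$ we have $\bar w_1=0$. So $\tau(\theta g)=0$ for every choice of $v$ and $E$. Nevertheless $g$ is nonzero on the psc manifold $\RP^3\times\RP^3$. This class is detected in the proof of Lemma~\ref{sharp} by the summand $C$ of $H_-$.

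\appendix

\section{Manifolds whose universal cover is not spin}

We prove part (3) of Theorem~\ref{main}. By Theorem~\ref{bordism}, it is enough to show that every class of dimension $n\geq5$ in the oriented bordism of $BV$, twisted by any character, is represented by a psc manifold. Let $\mathfrak N_*$ denote unoriented bordism.

\begin{lemma}\label{unoriented}
For $n\geq3$, every class in $\mathfrak N_n(BV)$ is represented by a psc manifold.
\end{lemma}

\begin{proof}
The ring $\mathfrak N_*$ is generated by even dimensional projective spaces and by Milnor hypersurfaces which are projective bundles with fibres of dimension at least $2$. These have psc metrics. The kernel of $\mathfrak N_*(BV)\lra H_*BV$ is $\mathfrak N_{>0}\cdot\mathfrak N_*(BV)$, so we need only represent each homology class.

A basis of $H_*BV$ is given by the products $\RP^{a_1}\times\cdots\times\RP^{a_r}$. Such a product has a psc metric unless it is a torus. The class of $T^3$ in $H_3B(\Z/2)^3$ is the sum of the classes of the seven maps $\RP^3\lra B\langle v\rangle$. Indeed, the sum of the values of a cubic monomial over $\F_2^3$ is $1$ for $xyz$, and $0$ for the others. Multiplying by $T^{n-3}$ finishes the proof.
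\end{proof}

Suppose first that the twisting character is nontrivial, with kernel $V'$. Then the twisted oriented bordism group is $\mathfrak N_n(BV')$, and Lemma~\ref{unoriented} applies.

If the character is trivial, we use induction on $r$. The case $r=0$ is due to Gromov and Lawson \cite{GL}. For $V=\Z/2\times V'$, there is the exact Smith sequence
\[
MSO_n(BV')\lra MSO_n(BV)\lra\mathfrak N_{n-1}(BV'),
\]
whose second map takes the submanifold dual to the class $t$ of the factor $\Z/2$. By Lemma~\ref{unoriented}, any class on the right is represented by a psc manifold $Y$. The flat circle bundle $P(\det TY\oplus\R)$ is orientable and has a psc metric. Let $t$ be the class of its tautological line bundle. The submanifold dual to $t$ is then a section, which is a copy of $Y$. So the classes of psc manifolds map onto $\mathfrak N_{n-1}(BV')$. By induction they also contain the image of $MSO_n(BV')$. \qed

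\end{document}
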